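# Uniqueness for compressible Navier–Stokes flows with merely bounded density and potential temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the compressible Navier–Stokes equations with potential temperature transport and pressure $(\rho\theta)^\gamma$, for any $\gamma>1$, in two and three dimensions. The initial density and potential temperature are only bounded and measurable, and vacuum is allowed. In three dimensions the initial velocity has the critical regularity $B^{1/2}_{2,1}$. We construct a local solution and prove that it is unique among all renormalized finite-energy weak solutions, including those with unbounded density. It is global when the energy and the critical norm are small, however large the variation of $\theta$. In the isentropic case this gives uniqueness of the three-dimensional solutions of Hoff and Desjardins with such data.

## 1. Introduction

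On $\Omega=\mathbb R^d$ or $\mathbb T^d$, with $d\in\{2,3\}$, consider

$$
\begin{gathered}
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_tZ+\operatorname{div}(Zu)=0,\\
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla Z^\gamma=Lu .
\end{gathered}\tag{1.1}
$$

Here $Z=\rho\theta$, where $\theta$ is the potential temperature, and $L=\mu\Delta+(\mu+\lambda)\nabla\operatorname{div}$. We assume $\gamma>1$, $\mu>0$ and $\nu:=2\mu+\lambda>0$. The isentropic system is the case $\theta\equiv1$.

### 1.1. Previous results

**Strong solutions.** Zhai, Li and Zhou [ZLZ] proved global well-posedness of (1.1) near a constant state in critical Besov spaces. Li, Ni and Wang [LNW] obtained decay rates and the low Mach number limit. In this theory $\rho$ and $\theta$ are continuous and uniformly close to constants.

**Weak solutions.** For the three-dimensional isentropic system, global weak solutions exist when $\gamma>3/2$ [Li, FNP]. Recent preprints reach $\gamma>4/3$ [HPZ] and $\gamma>9/8$ [LZh]. For variable $\theta$, see [Ma]. The classical weak–strong uniqueness theorems [Ge, FJN, LS] require derivatives of the density of the strong solution.

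**Solutions with bounded density.** Hoff [H1, H2] and Desjardins [De] constructed isentropic solutions whose density is only bounded. Their velocity is log-Lipschitz [HS], but need not be Lipschitz, and their uniqueness is a long-standing question. Uniqueness was known:

- for linear pressure laws [H3, DM];
- for nonlinear pressure laws when the density has Sobolev or striated regularity [H3, DFP, LZo], with a recent extension to heat-conducting fluids [FM];
- in two dimensions for bounded densities, by recent work of Pescatore and Violini [PV].

To my knowledge, the three-dimensional problem with nonlinear pressure was open. Nor was a solution with rough density known to be unique among weak solutions with unbounded density, in either dimension. We prove both statements.

### 1.2. Results

Fix $0<\theta_*\le\theta^*$ and a constant $Z_\infty$. On $\mathbb R^d$ this constant is the far-field value of $Z$, and on $\mathbb T^d$ it is the mean of $Z_0$. We assume $Z_\infty>0$, except that on $\mathbb R^3$ we also allow $Z_\infty=0$ with $0<\int\rho_0<\infty$. Put

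$$H(z)=\gamma\int_{Z_\infty}^z(z-y)y^{\gamma-2}\,dy .$$

The initial data always satisfy

$$
\begin{gathered}
0\le\rho_0\in L^\infty,\qquad Z_0=\rho_0\theta_0,\qquad \theta_*\le\theta_0\le\theta^*,\\
E_0:=\int\Big(\tfrac12\rho_0|u_0|^2+H(Z_0)\Big)<\infty .
\end{gathered}\tag{1.2}
$$

Write $\|\cdot\|_n$ for the norm of $L^n(\Omega)$. On $\mathbb R^3$ let $D^1=\{f\in L^6:\nabla f\in L^2\}$, and on the other domains let $D^1=H^1$. Set

$$\mathcal B(f,g)=\int\big(\mu\nabla f:\nabla g+(\mu+\lambda)\operatorname{div}f\operatorname{div}g\big),$$

so that $\mathcal B(f,f)\ge\min(\mu,\nu)\|\nabla f\|_2^2$.

**Definition.** A *weak solution* on $[0,T]$ is a distributional solution of (1.1), with the given initial data, that has the following three properties.

1. $\rho\ge0$, $\theta_*\rho\le Z\le\theta^*\rho$, and $u\in L^2(0,T;D^1)$.
2. For every $b\in C^1_c(\mathbb R^2)$, the function $b=b(\rho,Z)$ has initial value $b(\rho_0,Z_0)$ and satisfies
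$$\partial_tb+\operatorname{div}(bu)+(\rho\,\partial_\rho b+Z\,\partial_Zb-b)\operatorname{div}u=0.\tag{1.3}$$
3. For almost every $t$,
$$\int\Big(\tfrac12\rho|u|^2+H(Z)\Big)(t)+\int_0^t\mathcal B(u,u)\le E_0.\tag{1.4}$$

For $\theta\equiv1$ these are the usual renormalized weak solutions of Lions and Feireisl. Property 2 is automatic if $\rho$ is locally square integrable in space-time [DL].

Throughout the paper,

$$s=\tfrac12\ \text{ if }d=3,\qquad s\in(0,\tfrac12]\text{ is arbitrary if }d=2 .$$

**Theorem 1.** *Assume (1.2) and $u_0=u_0'+u_0''$, with $u_0'\in B^s_{2,1}$ and $u_0''\in D^1$. There are $T^*\in(0,\infty]$ and a weak solution on $[0,T^*)$, whose density is bounded on $[0,T]\times\Omega$ for each $T<T^*$, with the following properties.*

**(a) Uniqueness.** *Every weak solution with the same data coincides with it on their common interval of existence.*

**(b) Continuation.** *If $T^*<\infty$, then either $\rho$ is unbounded on $(0,T^*)\times\Omega$, or $d=3$ and $\|\nabla u(t)\|_2\ge c(T^*-t)^{-1/4}$ for almost every $t$ near $T^*$.*

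**(c) Global existence.** *For every $M\ge1$ there is $\varepsilon>0$ such that, if*

$$Z_0\le M,\qquad\|u_0''\|_{D^1}\le M,\qquad E_0+\|u_0'\|_{B^s_{2,1}}\le\varepsilon,$$

*then $T^*=\infty$ and $Z\le6M$.*

In (c), $\theta_0$ is any measurable function with values in $[\theta_*,\theta^*]$. It need not have a limit at infinity. Parts (a) and (b) immediately give the following.

**Corollary 2.** *For data as in Theorem 1, suppose that some weak solution on $[0,T]$ has bounded density. If $d=3$, suppose also that $\nabla u\in L^4(t,T;L^2)$ for all $t>0$. Then it is the only weak solution with these data.*

For the pressure $\rho^\gamma$, this applies to the solutions of Desjardins, and to those of Hoff with $u_0\in H^\beta$, $\beta>d/2-1$.

Part (a) follows from a weak–strong principle. For a solution with bounded density, put $\pi=Z^\gamma-Z_\infty^\gamma$ and define

$$
\nu(\Delta-1)\phi=\pi,\qquad v=\nabla\phi,\qquad w=u-v,\qquad G=\operatorname{div}u-\pi/\nu=\operatorname{div}w+\phi .\tag{1.5}
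$$

Thus $w$ is the effective velocity and $\nu G$ is the effective viscous flux. A weak solution on $[0,T]$ is called *regular* if $\rho$ is bounded, the distribution $\dot u=\partial_tu+u\cdot\nabla u$ is a function, and

$$
\begin{aligned}
&\operatorname*{ess\,sup}_{0<t<T}\big(t^{(1-s)/2}\|\nabla u\|_2+t\|\nabla w\|_\infty\big)\\
&\quad+\int_0^T\Big(t^{1-s}\|\sqrt\rho\,\dot u\|_2^2+t^{2-s}\|\dot u\|_{D^1}^2+t^{1/2}\|\dot u\|_\infty+\|\nabla w\|_\infty\Big)dt<\infty .
\end{aligned}\tag{1.6}
$$

No derivative of $\rho$ or $Z$ occurs in (1.6). A regular solution satisfies $\rho\dot u=Lu-\nabla\pi$.

**Theorem 3.** *Let $(\bar\rho,\bar Z,U)$ be a regular solution on $[0,T]$ with data $(\rho_0,Z_0,U_0)$. There are $C,\alpha_0>0$ with the following property. If $(\rho,Z,u)$ is a weak solution on $[0,T]$ with data $(\rho_0,Z_0,u_0)$, and $\varepsilon_0:=\|\sqrt{\rho_0}(u_0-U_0)\|_2\le1$, then*

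$$\operatorname*{ess\,sup}_{0<t<T}\|\sqrt\rho\,(u-U)\|_2\le C\varepsilon_0^{\alpha_0}.$$

*If $\varepsilon_0=0$, then $(\rho,Z,u)=(\bar\rho,\bar Z,U)$ almost everywhere.*

We do not treat boundaries, or the data of [H1] whose velocity has no positive regularity. We also require finite energy, which the three-dimensional result of [ZLZ] does not.

### 1.3. Method

A small displacement of a rough density can change it substantially in $L^2$, so the usual relative entropy estimate does not close. We combine three ideas.

1. We compare effective velocities [H1, Ha, DFP]. The difference of the pressures is then needed only in negative Sobolev norms.
2. We estimate these norms by coupling the particle paths of the two solutions, in the spirit of [Lo, CD]. A path is stopped when its density becomes large. The mass of the stopped paths is quadratically small.
3. The resulting test function is too rough for a weak solution. We replace it by a space-time Lipschitz truncation, as in [AF]. This is what allows every $\gamma>1$.

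The losses are linear in the truncation level, and the errors are exponentially small. The argument therefore closes as in Yudovich's theorem [Yu]. The critical time weights follow work on inhomogeneous incompressible fluids [Zh, HSWZ].

## 2. Preliminaries

Constants may depend on $\Omega,\mu,\lambda,\gamma,\theta_*,\theta^*,Z_\infty,s$. Statements at a fixed time hold for almost every time, and limits in time are essential limits. On $\mathbb R^d$, integrations by parts are justified with cutoffs $\chi(x/R)$. The errors vanish because the fluxes concerned lie in $L^1_t(L^1+L^{3/2})$.

Let $p=2+2s$ and $q=2+2/s$. For $d=3$ these are $3$ and $6$. We have

$$\frac1p+\frac1q=\frac12,\qquad\frac1p=\frac{1-s}2+\frac sq,\qquad\frac dq\le s.\tag{2.1}$$

For a weak solution and $f\in D^1$,

$$\|f\|_q\le C\|f\|_{D^1}\le C\big(\|\sqrt\rho f\|_2+\|\nabla f\|_2\big),\tag{2.2}$$

where $C$ depends on an upper bound for $E_0$. If $Z_\infty>0$, the right side also controls $\|f\|_{H^1}$. Indeed, on $\mathbb R^d$ the set $\{Z<Z_\infty/2\}$ has bounded measure, and the Gagliardo–Nirenberg inequality applies. On $\mathbb T^d$, the mass and energy give $\rho\ge c$ on a set of measure at least $c$, and Poincaré's inequality applies. On $\mathbb R^3$, (2.2) is Sobolev's inequality.

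Let $\mathcal M$ be the Hardy–Littlewood maximal operator. For $f\in W^{1,1}_{\rm loc}$ and $x,y$ outside a null set,

$$|f(x)-f(y)|\le C|x-y|\big(\mathcal M|\nabla f|(x)+\mathcal M|\nabla f|(y)\big).\tag{2.3}$$

The Calderón–Zygmund theorem gives

$$\|(\Delta-1)^{-1}f\|_{W^{2,n}}\le Cn\|f\|_n\qquad(2\le n<\infty).\tag{2.4}$$

If $\|g\|_n\le Cn$ for all $n\ge2$, then Chebyshev's inequality with $n$ proportional to $\Lambda$ gives

$$|\{|g|>\Lambda\}|+\int_{\{|g|>\Lambda\}}|g|^2\le Ce^{-c\Lambda}\qquad(\Lambda\ge1).\tag{2.5}$$

The same bound holds for $\mathcal Mg$.

**Lemma 2.1 (superposition).** *Let $(\mathfrak f_t)_{0\le t\le T}$ be a vaguely continuous family of nonzero Radon measures on $\Omega\times\mathbb R^2$, with uniformly bounded mass on unit balls. Suppose that $\partial_t\mathfrak f+\operatorname{div}(\mathbf b\,\mathfrak f)=0$ and $\iint|\mathbf b|^2d\mathfrak f_t\,dt<\infty$. Then there is a $\sigma$-finite measure $\eta$ on absolutely continuous integral curves of $\mathbf b$ whose marginal at time $t$ is $\mathfrak f_t$.*

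*Proof.* For finite mass this is [AGS, Theorem 8.2.1]. We check that its proof allows infinite mass.

Convolve with a Gaussian, and put $\mathbf b^\epsilon=(\mathbf b\mathfrak f)^\epsilon/\mathfrak f^\epsilon$. By Jensen's inequality, $\iint|\mathbf b^\epsilon|^2\mathfrak f^\epsilon\le\iint|\mathbf b|^2\mathfrak f$. A trajectory of $\mathbf b^\epsilon$ that escapes to infinity, forward or backward in time, has infinite action. Such trajectories are therefore negligible, and the flow defines a path measure $\eta^\epsilon$ with marginals $\mathfrak f^\epsilon_t$.

The action bound gives tightness on paths starting in any fixed ball. It also shows that paths of diameter greater than $R$ have mass at most $CR^{-2}$. A diagonal limit $\eta$ thus has marginals $\mathfrak f_t$. For a continuous compactly supported field $\mathbf c$, lower semicontinuity gives

$$\int\Big|\mathbf x(t)-\mathbf x(0)-\int_0^t\mathbf c(t',\mathbf x(t'))\,dt'\Big|^2d\eta(\mathbf x)\le T\iint|\mathbf b-\mathbf c|^2\,d\mathfrak f_{t'}\,dt' .$$

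Let $\mathbf c\to\mathbf b$ in $L^2(\mathfrak f)$. ∎

**Lemma 2.2 (Lipschitz truncation).** *Let $Q=J\times\Omega$, where $J$ is a bounded interval of length at least one. Let $v=v(\sigma,x)$ be bounded, with $\nabla_{\sigma,x}v\in L^2(Q)$. For $\Lambda\ge1$ put $\Theta=\iint_Q(|\nabla_{\sigma,x}v|-\Lambda)_+^2$. There are a function $V$ and a set $\mathcal O\subset Q$ such that $V=v$ outside $\mathcal O$, $|V|\le C$, $|\nabla_{\sigma,x}V|\le C\Lambda$, and*

$$\Lambda^2|\mathcal O|+\|v-V\|_{H^1(Q)}^2+\sup_\sigma\|(v-V)(\sigma)\|_2^2\le C\Theta .$$

*The constant depends only on $d$ and $\|v\|_\infty$.*

*Proof.* Extend $v$ in $\sigma$ by reflection and periodicity. The maximal operator in $d+1$ variables is dominated by a composition of one-dimensional maximal operators. It is therefore bounded on $L^2$ of a period cell, uniformly in $J$.

Let $\mathcal O=\{\mathcal M|\nabla v|>2\Lambda\}$, enlarged by the null set in (2.3). Up to this null set, $\mathcal O\subset\{\mathcal M(|\nabla v|-\Lambda)_+>\Lambda\}$. Hence $\Lambda^2|\mathcal O|\le C\Theta$.

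By (2.3), $v$ is $C\Lambda$-Lipschitz outside $\mathcal O$. Let $V$ be its McShane extension, truncated componentwise at $\pm\|v\|_\infty$. The gradients of $v$ and $V$ agree almost everywhere outside $\mathcal O$, and $\iint_{\mathcal O}|\nabla v|^2\le2\Lambda^2|\mathcal O|+2\Theta$. This gives the $H^1$ bound. The last bound follows from the one-dimensional Sobolev inequality on $J$. ∎

## 3. Coupling the particle paths

Sections 3 and 4 prove Theorem 3. Constants may now depend on $T$ and on the regular solution. They do not depend on the parameter $\Lambda\ge1$.

### 3.1. Splitting the pressure

Let $K=e(1+Z_\infty+\|\bar Z\|_{L^\infty})$. Choose a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $[0,K]$ and to $0$ on $[2K,\infty)$. Define

$$
\begin{aligned}
P_\sharp(z)&=\int_0^z(1-\chi(y))\gamma y^{\gamma-1}dy,& H_\sharp(z)&=\int_0^z(z-y)P_\sharp'(y)\frac{dy}y,\\
\pi(z)&=z^\gamma-Z_\infty^\gamma-P_\sharp(z),& h(z)&=z\pi'(z)-\pi(z).
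\end{aligned}
$$

The functions $\pi$ and $h$ are bounded, and

$$\pi^2\le CH,\qquad0\le H_\sharp\le H,\qquad0\le P_\sharp\le C\big(H_\sharp+z\mathbf 1_{z\ge K}\big).\tag{3.1}$$

For the weak solution, write $\pi=\pi(Z)$ and $h=h(Z)$, and define $\phi,v$ by (1.5) with this truncated $\pi$. Thus $v=\mathcal T\pi$, where $\mathcal T=\nu^{-1}\nabla(\Delta-1)^{-1}$. Bars denote the corresponding quantities for the regular solution, on which the truncation has no effect. We write $\delta v=v-\bar v$, and similarly for other differences.

Uniformly in time, $\pi$ and $\bar\pi$ are bounded in $L^2\cap L^\infty$. Hence $\phi,\bar\phi,v,\bar v$ are bounded, and (2.5) applies to $\nabla v$ and $\nabla\bar v$. By (1.3),

$$\partial_t\pi+\operatorname{div}(\pi u)=-h\operatorname{div}u.\tag{3.2}$$

In particular $v\in H^1(0,T;L^2)$.

The function $H_\flat=H-H_\sharp$ is affine for large $z$, and $zH_\flat'-H_\flat=\pi$. Integrate its renormalized equation and subtract the result from (1.4). This gives

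$$\int\Big(\tfrac12\rho|u|^2+H_\sharp(Z)\Big)(t)+\int_0^t\mathcal B(u,u)\le\tfrac12\int\rho_0|u_0|^2+\int_0^t\!\!\int\pi\operatorname{div}u.\tag{3.3}$$

Our main unknown is the difference of the effective velocities,

$$W=u-U-\delta v.$$

It satisfies

$$\operatorname{div}u=\operatorname{div}W+\delta\phi+\bar G+\pi/\nu,\qquad\operatorname{div}U=\bar G+\bar\pi/\nu.\tag{3.4}$$

### 3.2. Bounds on the regular solution

Write $\bar D=\partial_t+U\cdot\nabla$ and $\dot U=\bar DU$. Define

$$
\begin{aligned}
a&=1+\|U\|_{D^1}+\|\sqrt{\bar\rho}\,\dot U\|_2+\|\nabla\bar w\|_\infty,\\
k&=t^{1-s/2}\|\dot U\|_{D^1}+t^{1/2}\|\bar\rho^{1/p}\dot U\|_p,\\
A&=a+k^2+t^{1/2}\|\dot U\|_\infty+t^{-1/2}.
\end{aligned}
$$

Then $A\in L^1(0,T)$ by (1.6). For the second term of $k$, use the consequence of (2.1)

$$t^{1/2}\|\bar\rho^{1/p}\dot U\|_p\le C\big(t^{(1-s)/2}\|\sqrt{\bar\rho}\,\dot U\|_2\big)^{1-s}\big(t^{1-s/2}\|\dot U\|_q\big)^s .$$

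Since $\nu\Delta\bar G=\operatorname{div}(\bar\rho\dot U)$, we have

$$
\|U\|_\infty+\|\nabla U\|_q+\|\bar G\|_{H^1\cap L^\infty}\le Ca,\qquad\|\nabla\bar G\|_q\le Ct^{s/2-1}k.\tag{3.5}
$$

We also have

$$\|\bar D\bar v\|_{L^2\cap L^\infty}\le Ca.\tag{3.6}$$

Indeed, (3.2) gives

$$\bar D\bar v=U\cdot\nabla\mathcal T\bar\pi-\mathcal T\operatorname{div}(U\bar\pi)-\mathcal T(\bar h\operatorname{div}U),$$

which proves the $L^2$ bound. The kernel $\mathcal K$ of $\mathcal T$ is integrable and satisfies $|\nabla\mathcal K(x)|\le C|x|^{-d}e^{-|x|/2}$. The first two terms together equal

$$\int\big((U(x)-U(y))\cdot\nabla\big)\mathcal K(x-y)\,\bar\pi(y)\,dy.$$

They are bounded by $Ca$, because $|U(x)-U(y)|\le Ca|x-y|^{1-d/q}$.

### 3.3. Stopped paths

Choose a smooth nondecreasing function $\beta$, equal to the identity on $[0,2K\max(1,\theta_*^{-1})]$ and constant near infinity. Let $\mathfrak f_t$ be the image of $\rho(t)\,dx$ under $x\mapsto(x,\beta(\rho),\beta(Z))$.

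For smooth $\psi$, the function $\rho\,\psi(\beta(\rho),\beta(Z))$ is a constant multiple of $\rho$ at large densities. Thus (1.3) applies to it. It follows that $\mathfrak f$ solves the continuity equation with velocity

$$\mathbf b=\big(u,\,-\rho\beta'(\rho)\operatorname{div}u,\,-Z\beta'(Z)\operatorname{div}u\big)\in L^2(\mathfrak f).$$

Apply Lemma 2.1 to the vaguely continuous representative of $\mathfrak f$. We obtain a measure $\eta$ on paths $(X,\varrho,z)$ such that $X(t)$ has law $\rho(t)\,dx$ and $X'=u(t,X)$. On the torus we lift $X$ to $\mathbb R^d$. Norms in $L^n(\eta)$ are written $\|\cdot\|_{n,\eta}$.

Let $\tau=\inf\{t:z(t)\ge K\}$, with $\inf\emptyset=\infty$. For almost every $t<\tau$ we have $(\varrho,z)=(\rho,Z)(t,X)$. Moreover,

$$\int\!\!\int_0^{\tau\wedge T}|\operatorname{div}u(t,X)|^2dt\,d\eta\le\frac K{\theta_*}\int_0^T\|\operatorname{div}u\|_2^2<\infty .$$

Hence, on almost every path and for $t\le\tau$,

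$$z(t)=Z_0(X(0))\exp\Big(-\int_0^t\operatorname{div}u(t',X)\,dt'\Big),\qquad\frac{z(t)}{\varrho(t)}=\theta_0(X(0)).\tag{3.7}$$

By (2.4) and Morrey's inequality, $\bar v$ is log-Lipschitz in space. So $U=\bar w+\bar v$ has a unique flow. Let $Y$ be its trajectory starting from $X(0)$. The construction above, applied to the regular solution, shows that $Y(t)$ has law $\bar\rho(t)\,dx$. It also shows that $\bar z=\bar Z(t,Y)$ and $\bar\varrho=\bar\rho(t,Y)$ satisfy (3.7), with $U,Y$ in place of $u,X$, on all of $[0,T]$.

Define

$$
\begin{gathered}
\xi(t)=(X-Y)(t\wedge\tau),\qquad\ell(t)=\log\frac z{\bar z}(t\wedge\tau),\qquad m(t)=\eta\{\tau\le t\},\\
N=\|\xi\|_{2,\eta}+\|\xi\|_{p,\eta}+\|\ell\|_{2,\eta}.
\end{gathered}
$$

Split $\rho=\rho^\circ+\rho^\dagger$ and $\bar\rho=\bar\rho^\circ+\bar\rho^\dagger$ into the contributions of $\{t<\tau\}$ and $\{\tau\le t\}$. A stopped path has $\ell\ge1$. Therefore

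$$\rho^\circ\le\frac K{\theta_*},\qquad\int_{\{Z\ge K\}}\rho\le\int\rho^\dagger=\int\bar\rho^\dagger=m\le\|\ell\|_{2,\eta}^2,\tag{3.8}$$

and consequently

$$\int\rho|f|^2\le C\|f\|_2^2+m\|f\|_\infty^2.\tag{3.9}$$

Both $\rho^\circ$ and $\bar\rho^\circ$ are bounded. Thus (2.3) and Hölder's inequality give

$$\big\|\mathbf 1_{t<\tau}\big(f(X)-f(Y)\big)\big\|_{n,\eta}\le C\|\xi\|_{r,\eta}\|\nabla f\|_j,\qquad\frac1n=\frac1r+\frac1j,\quad j>1.\tag{3.10}$$

For $r\in\{2,p\}$, (2.1) and (2.2) give

$$\|(\rho^\circ)^{1/r}f\|_r\le C\|\sqrt\rho f\|_2^{1-s}\big(\|\sqrt\rho f\|_2+\|\nabla f\|_2\big)^s.\tag{3.11}$$

Apply this to $u$, and its analogue to $U$. With (3.7) and the energy bounds, we obtain

$$\|\xi\|_{2,\eta}+\|\xi\|_{p,\eta}\le Ct^{1-s/2},\qquad\|\ell\|_{2,\eta}\le Ct^{1/2}.\tag{3.12}$$

### 3.4. Estimates from the coupling

**Lemma 3.1.** *Let $b\in\{\pi,h,h\pi\}$ and $r\in\{2,p\}$. For compactly supported $f$,*

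$$\Big|\int\big(b(Z)-b(\bar Z)\big)f\Big|\le CN\big(\|f\|_2+\|\nabla f\|_{r'}\big).$$

*Consequently, $\|\delta\phi\|_{H^1\cap W^{1,p}}+\|\sqrt\rho\,\delta v\|_2\le CN$.*

*Proof.* Write $b(z)-b(0)=z\tilde b(z)$. The function $\tilde b$ is bounded. On $(0,K]$ it is a linear combination of $z^{\gamma-1}$ and $z^{2\gamma-1}$, so it is Lipschitz in $\log z$ there.

By (3.7), the unstopped paths contribute

$$\int_{\{t<\tau\}}\theta_0(X(0))\big[\tilde b(z)f(X)-\tilde b(\bar z)f(Y)\big]d\eta .$$

By (3.10), this is at most $C\|\ell\|_{2,\eta}\|f\|_2+C\|\xi\|_{r,\eta}\|\nabla f\|_{r'}$.

The stopped paths contribute the integrals of $f$ against $\theta\tilde b(Z)\rho^\dagger$ and its barred analogue. These functions are bounded by $\sup|b-b(0)|$ and have $L^1$ norm at most $Cm$. Their $L^2$ norms are thus at most $Cm^{1/2}\le CN$.

Since $W^{1,r'}\subset L^2$, it follows that $\|\delta\pi\|_{W^{-1,r}}\le CN$. Elliptic regularity and (3.9) finish the proof. ∎

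**Lemma 3.2.** $\ \|\bar D\,\delta v\|_2\le C\|W\|_{D^1}+CaN$.

*Proof.* By (3.2) and (3.4), $\partial_t\delta\pi+\operatorname{div}(U\delta\pi)=-S$, where

$$S=\operatorname{div}\big(\pi(W+\delta v)\big)+h(\operatorname{div}W+\delta\phi)+\bar G\,\delta h+\nu^{-1}\delta(h\pi).$$

We have $\|\pi W\|_2\le\|\pi\|_p\|W\|_q$. For a test function $\psi$, (2.1) and (3.5) give

$$\|\bar G\psi\|_2+\|\nabla(\bar G\psi)\|_{p'}\le Ca\|\psi\|_{H^1}.$$

Lemma 3.1 therefore yields $\|S\|_{H^{-1}}\le C\|W\|_{D^1}+CaN$.

Put $\mathbb A=\nabla U+\nabla U^{\mathsf T}-(\operatorname{div}U)I$. Direct differentiation gives

$$(\Delta-1)(U\cdot\nabla\varphi)=\operatorname{div}\big(U(\Delta-1)\varphi\big)+\operatorname{div}(\mathbb A\nabla\varphi)+\varphi\operatorname{div}U .$$

Take $\varphi=\delta\phi$ and apply $\nu\mathcal T$. We obtain

$$\bar D\,\delta v=-\mathcal TS+\nu\mathcal T\big(\operatorname{div}(\mathbb A\,\delta v)+\delta\phi\operatorname{div}U\big)-\sum_j\delta v_j\nabla U_j .$$

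The operator $\mathcal T$ maps $H^{-1}$ to $L^2$. The last two terms have $L^2$ norm at most $C\|\nabla U\|_q\|\delta\phi\|_{W^{1,p}}\le CaN$. ∎

**Lemma 3.3.** *The quantity $\|\sqrt\rho(u-U)\|_2$ is bounded on $(0,T)$, and*

$$\lim_{t\to0}\int\rho|u|^2=\int\rho_0|u_0|^2,\qquad\liminf_{t\to0}\|\sqrt\rho(u-U)\|_2\le\varepsilon_0 .$$

*Proof.* The kinetic energy bounds give $\|X(t)-X(0)\|_{2,\eta}+\|Y(t)-X(0)\|_{2,\eta}\le Ct$. For $g\in C_c^\infty$, (3.3) and the weak attainment of the data give

$$\limsup_{t\to0}\int\rho|u-g|^2\le\int\rho_0|u_0-g|^2.$$

Approximating $u_0$ by $g$ in $L^2(\rho_0)$, we find that $u(t,X(t))\to u_0(X(0))$ in $L^2(\eta)$. In the same way, $U(t,Y(t))\to U_0(X(0))$.

Finally, write $U=\bar w+\bar v$ and use (3.10) with $(n,r,j)=(2,p,q)$:

$$\|U(t,X)-U(t,Y)\|_{2,\eta}\le Ct\|\nabla\bar w\|_\infty+C\|\xi\|_{p,\eta}+Cm^{1/2}.$$

The right side is bounded by (1.6) and (3.12). Its lower limit at $t=0$ is zero, since $\|\nabla\bar w\|_\infty$ is integrable. ∎

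We can now define the bounded nondecreasing functions

$$
\begin{aligned}
\mathcal E(t)&=\operatorname*{ess\,sup}_{(0,t)}\int\big(\rho|W|^2+H_\sharp(Z)\big)+\int_0^t\|\nabla W\|_2^2,\\
F(t)&=\mathcal E(t)^{1/2}+\sup_{0<t'\le t}\left(\frac{\|\xi(t')\|_{2,\eta}+\|\xi(t')\|_{p,\eta}}{t'^{\,1-s/2}}+\frac{\|\ell(t')\|_{2,\eta}}{t'^{\,1/2}}\right),
\end{aligned}
$$

with $F(0)=0$. Note that $N\le CF$ and $m\le tF^2$.

**Lemma 3.4.** *For $\Lambda\ge1$ and $\epsilon>0$,*

$$F(t)\le C\mathcal E(t)^{1/2}+C\Lambda\int_0^tAF+C\Big(\int_0^tAF^2\Big)^{1/2}+Ce^{-c\Lambda},\tag{3.13}$$

$$m(t)\le\epsilon\,\mathcal E(t)+C_\epsilon\int_0^tAF^2.\tag{3.14}$$

*Proof.* For $t<\tau$,

$$\xi'=(W+\delta v)(X)+\big[\bar w(X)-\bar w(Y)\big]+\big[\bar v(X)-\bar v(Y)\big].$$

If $\mathcal M|\nabla\bar v|\le\Lambda$ at both $X$ and $Y$, the last bracket is at most $C\Lambda|\xi|$. The other unstopped paths have mass at most $Ce^{-c\Lambda}$ by (2.5), and $\bar v$ is bounded. Hence, for $r\in\{2,p\}$,

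$$\|\xi'\|_{r,\eta}\le\|(\rho^\circ)^{1/r}W\|_r+CN+C(a+\Lambda)\|\xi\|_{r,\eta}+Ce^{-c\Lambda}.$$

By (3.11) and Hölder's inequality in time, the integral of the first term over $(0,t)$ is at most $Ct^{1-s/2}\mathcal E(t)^{1/2}$. Also $N\le Ct^{1/2}F$. Integrating and dividing by $t^{1-s/2}$ gives the part of (3.13) that concerns $\xi$.

By (3.4) and (3.7), for $t<\tau$,

$$-\ell'=(\operatorname{div}W+\delta\phi)(X)+\big[\bar G(X)-\bar G(Y)\big]+\nu^{-1}(z^\gamma-\bar z^\gamma).$$

Here $|z^\gamma-\bar z^\gamma|\le C|\ell|$. By (3.10) and (3.5), the bracket has $L^2(\eta)$ norm at most $C\|\xi\|_{p,\eta}\|\nabla\bar G\|_q\le CkF$. Thus

$$\|\ell'\|_{2,\eta}\le C\|\nabla W\|_2+C(1+k)F.$$

Cauchy–Schwarz in time completes (3.13). Inequality (3.14) follows from $m(t)\le2\int_0^t\|\ell\|_{2,\eta}\|\ell'\|_{2,\eta}$. ∎

## 4. Proof of Theorem 3

### Step 1. The test function

Fix $T_1\in(0,T]$ and $\Lambda\ge1$. Let $\kappa\ge1$ be a constant, to be chosen in Step 3. Until then, all other constants are independent of $\kappa$. No constant depends on $T_1$.

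Use the time variable $\sigma=\kappa\int_0^ta$. Extend $v$ by its initial value to $-1<\sigma<0$, and let $J=(-1,\sigma(T_1))$.

By (3.2), $\partial_tv=-\mathcal T(\operatorname{div}(\pi u)+h\operatorname{div}u)$. Insert $u=(U+\delta v)+W$. By (2.4) and (3.5), the contribution of $U+\delta v$ has $L^n$ norm at most $Cna$ for all $n\ge2$. The contribution of $W$ has $L^2$ norm at most $C\|W\|_{D^1}$. Therefore

$$|\nabla_{\sigma,x}v|\le g_1+g_2,\qquad\|g_1\|_n\le Cn,\qquad\|g_2\|_2\le C(\kappa a)^{-1}\|W\|_{D^1},$$

with $g_2=0$ for $\sigma<0$. By (2.5), the quantity $\Theta$ of Lemma 2.2 satisfies

$$\Theta\le C\kappa^{-1}\mathcal E(T_1)+C\kappa e^{-c\Lambda}.\tag{4.1}$$

Let $V$ and $\mathcal O$ be given by that lemma, and let $\mathcal O_t$ be the time slices of $\mathcal O$. Put

$$\mathcal R(t)=\kappa a\big(\Lambda^2|\mathcal O_t|+\|v-V\|_{H^1}^2\big).$$

In the original time variable,

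$$
\begin{gathered}
|V|\le C,\qquad|\nabla V|\le C\Lambda,\qquad|\partial_tV|\le C\kappa\Lambda a,\\
\sup_{t\le T_1}\|v-V\|_2^2+\int_0^{T_1}\mathcal R\le C\Theta .
\end{gathered}\tag{4.2}
$$

Set

$$\mathcal U=\bar w+V,\qquad\widetilde W=u-\mathcal U=W+v-V.$$

By (2.2), (3.9) and Lemma 3.1,

$$
\begin{gathered}
\|\sqrt\rho(u-U)\|_2\le CF,\qquad\|\sqrt\rho\,\widetilde W\|_2^2\le C\big(F^2+|\mathcal O_t|\big),\\
\|W\|_{D^1}+\|\widetilde W\|_{D^1}\le C\big(\|\nabla W\|_2+F+\mathcal R^{1/2}\big).
\end{gathered}\tag{4.3}
$$

### Step 2. The relative energy inequality

Let $t_0>0$. We have $\partial_t\bar w=\dot U-\bar D\bar v-U\cdot\nabla\bar w$. By (1.6), (3.6) and (4.2), $\mathcal U$ is bounded on $(t_0,T_1)\times\Omega$, and there

$$\mathcal U\in L^2D^1,\qquad\nabla_{t,x}\mathcal U\in L^1L^\infty,\qquad\sqrt\rho\,\mathcal U\in L^\infty L^2,\qquad\sqrt\rho\,\partial_t\mathcal U\in L^1L^2 .$$

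For the last property, use (3.9) if $Z_\infty>0$, and finite mass if $Z_\infty=0$.

After mollification and cutoff, we may therefore test the momentum equation with $\mathcal U$ and the continuity equation with $|\mathcal U|^2/2$. Write $D=\partial_t+u\cdot\nabla$. The two identities are

$$
\begin{aligned}
\Big[\int\rho u\cdot\mathcal U\Big]_{t_0}^t&=\int_{t_0}^t\Big(\int\rho u\cdot D\mathcal U+\int(\pi+P_\sharp)\operatorname{div}\mathcal U-\mathcal B(u,\mathcal U)\Big),\\
\Big[\tfrac12\int\rho|\mathcal U|^2\Big]_{t_0}^t&=\int_{t_0}^t\!\!\int\rho\,\mathcal U\cdot D\mathcal U .
\end{aligned}
$$

Subtract the first from (3.3) and add the second. The viscous terms and the terms containing $\pi$ combine into $\mathcal B(u,\widetilde W)-\int\pi\operatorname{div}\widetilde W$. Now $u=U+W+\delta v$, and

$$
\mathcal B(U,\widetilde W)=\int\bar\pi\operatorname{div}\widetilde W-\int\bar\rho\,\dot U\cdot\widetilde W,\qquad
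\mathcal B(\delta v,\widetilde W)=\int(\delta\pi+\nu\,\delta\phi)\operatorname{div}\widetilde W .
$$

Thus the rough pressure difference $\delta\pi$ cancels. We also have

$$D\mathcal U=\dot U+\bar D(V-\bar v)+(u-U)\cdot\nabla\mathcal U.$$

Let $t_0\to0$ along a sequence given by Lemma 3.3. By (3.9), (3.12) and (4.2), the initial terms have upper limit at most $C(\varepsilon_0^2+\Theta)$. For almost every $t<T_1$ we obtain

$$\int\Big(\tfrac12\rho|\widetilde W|^2+H_\sharp\Big)(t)+\int_0^t\mathcal B(W,\widetilde W)\le C(\varepsilon_0^2+\Theta)+\sum_{i=1}^5\int_0^t|I_i|,\tag{4.4}$$

where

$$
\begin{gathered}
I_1=\int(\rho-\bar\rho)\,\dot U\cdot\widetilde W,\qquad I_2=\int\rho\,\widetilde W\cdot\bar D(V-\bar v),\\
I_3=\int\rho\,\widetilde W\cdot\big((u-U)\cdot\nabla\mathcal U\big),\qquad I_4=\int P_\sharp\operatorname{div}\mathcal U,\qquad I_5=\nu\int\delta\phi\operatorname{div}\widetilde W .
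\end{gathered}
$$

### Step 3. The error terms

In $I_1$, the unstopped paths contribute at most

$$C\|\xi\|_{p,\eta}\|\nabla(\dot U\cdot\widetilde W)\|_{p'}\le C\|\xi\|_{p,\eta}\|\dot U\|_{D^1}\|\widetilde W\|_{D^1}\le CkF\|\widetilde W\|_{D^1},$$

by (3.10). For the stopped paths, use $m\le tF^2$ and $|v-V|\le C$:

$$
\begin{aligned}
\int\rho^\dagger|\dot U||\widetilde W|&\le\|\dot U\|_\infty m^{1/2}\big(\|\sqrt\rho\,W\|_2+Cm^{1/2}\big)\le CAF^2,\\
\int\bar\rho^\dagger|\dot U||\widetilde W|&\le Cm^{1/2}\|\bar\rho^{1/p}\dot U\|_p\|\widetilde W\|_q\le CkF\|\widetilde W\|_{D^1}.
\end{aligned}
$$

For $I_2$, first consider the set $\{Z<K\}\setminus\mathcal O_t$. There $\rho$ is bounded, $\widetilde W=W$, and $\bar D(V-\bar v)=\bar D\,\delta v$, so Lemma 3.2 applies. The complement has $\rho$-mass at most $m+C|\mathcal O_t|$. On it, $|\bar D(V-\bar v)|\le C\kappa\Lambda a$ by (3.5), (3.6) and (4.2). Hence

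$$|I_2|\le CF\big(\|W\|_{D^1}+aF\big)+C\kappa\Lambda a\big(F^2+|\mathcal O_t|\big).$$

Since $|\nabla\mathcal U|\le C(a+\Lambda)$, the bounds (3.1), (3.8) and (4.3) give

$$|I_3|+|I_4|\le C(a+\Lambda)\big(F^2+|\mathcal O_t|\big).$$

Finally, Lemma 3.1 gives $|I_5|\le CF\|\nabla\widetilde W\|_2$.

By (4.3) and Young's inequality, for every $\epsilon>0$,

$$\sum_i|I_i|\le\epsilon\|\nabla W\|_2^2+C_\epsilon\big(\kappa\Lambda AF^2+\mathcal R\big).$$

On the left side of (4.4), use

$$\mathcal B(W,\widetilde W)\ge c\|\nabla W\|_2^2-C\mathcal R,\qquad\|\sqrt\rho\,W\|_2^2\le2\|\sqrt\rho\,\widetilde W\|_2^2+C\Theta+Cm.$$

Take the supremum over $t<T_1$, apply (3.14), and choose $\epsilon$ small. This yields

$$\mathcal E(T_1)\le C(\varepsilon_0^2+\Theta)+C\kappa\Lambda\int_0^{T_1}AF^2 .$$

Now fix $\kappa$ so large that the term $C\kappa^{-1}\mathcal E(T_1)$ coming from (4.1) is absorbed. Since $T_1$ was arbitrary, (3.13) gives, for all $t\le T$ and $\Lambda\ge1$,

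$$F(t)\le C\big(\varepsilon_0+e^{-c\Lambda}\big)+C\Lambda\int_0^tAF+C\Big(\Lambda\int_0^tAF^2\Big)^{1/2}.\tag{4.5}$$

### Step 4. Conclusion

Take a partition $0=t_0<\dots<t_n=T$, and put

$$S_j=\sup_{t_j\le t\le t_{j+1}}F(t)\exp\Big(-C_1\Lambda\int_{t_j}^tA\Big).$$

By (4.5),

$$S_j\le C\big(\varepsilon_0+e^{-c\Lambda}+\Lambda F(t_j)\big)+C\big(C_1^{-1}+C_1^{-1/2}\big)S_j .$$

Choose $C_1$ so that the last term is at most $S_j/2$. Then choose the partition so that $C_1\int_{t_j}^{t_{j+1}}A\le c/2$. Neither choice depends on $\Lambda$. We obtain

$$F(t_{j+1})\le Ce^{c\Lambda/2}\big(\varepsilon_0+e^{-c\Lambda}+\Lambda F(t_j)\big).$$

If $\varepsilon_0+F(t_j)=0$, let $\Lambda\to\infty$. Otherwise take $e^{-c\Lambda}=\min\{e^{-c},\varepsilon_0+F(t_j)\}$. Since $F$ is bounded, both cases give

$$F(t_{j+1})\le C\big(\varepsilon_0+F(t_j)\big)^{1/3}.$$

Thus $F(T)\le C\varepsilon_0^{3^{-n}}$, and (4.3) gives the stated estimate.

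If $\varepsilon_0=0$, then $F=0$. Almost no path is stopped, and $X=Y$. Hence $\rho=\bar\rho$, and $Z=\bar Z$ by (3.7). It follows that $\delta v=0$. Finally $W=0$ by (2.2), so $u=U$, including in the vacuum. ∎

## 5. Existence and proof of Theorem 1

For $u_0=u_0'+u_0''$ and $0<t\le1$, define

$$\omega(t)=t^{-s/2}\big\|\min\big(1,t^{1/2}(1-\Delta)^{1/2}\big)u_0'\big\|_2+t^{(1-s)/2}\big(1+\|u_0''\|_{D^1}\big).$$

The values of $\omega$ at comparable times are comparable. Summing over Littlewood–Paley blocks gives

$$\int_0^T\omega(t)\frac{dt}t\le C\|u_0'\|_{B^s_{2,1}}+CT^{(1-s)/2}\big(1+\|u_0''\|_{D^1}\big).\tag{5.1}$$

In particular the integral is finite, so it tends to zero with $T$.

**Proposition 5.1.** *For every $M\ge1$ there are $\varepsilon_1,C>0$ with the following property. Suppose that $\|Z_0\|_\infty<M$, $E_0<M$, $T_0\le1$ and $\int_0^{T_0}\omega\,dt/t<\varepsilon_1$. Then there is a regular solution on $[0,T_0]$, and*

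$$\|G\|_\infty\le\frac{C\omega(t)}t,\qquad\|G\|_{W^{1,q}}\le Ct^{-3/2},\qquad\int_0^{T_0}\|\operatorname{div}u\|_\infty\le\log\tfrac32.\tag{5.2}$$

*Proof.* First suppose that $\inf\rho_0>0$ and that the data differ from a constant state by $H^3$ functions. The local theory for symmetric hyperbolic–parabolic systems [VH, Ka] gives a solution that is continuous in $H^3$, with $u\in L^2H^4$. It persists as long as the $H^3$ norm and $1/\rho$ remain bounded.

In Steps 1–3 we work on a subinterval of $[0,T_0]$, starting at $0$, on which $Z\le2M$. The constants there depend on $M$, but not on higher norms or on $\inf\rho_0$. On $\mathbb R^3$ they are also uniform as $Z_\infty\to0$. We use the notation (1.5), and note that $\|\pi\|_2^2\le CE_0$.

**Step 1. Three differential inequalities.** The first two are Hoff's estimates [H1]. Put

$$
\begin{aligned}
y_1&=1+\|\nabla u\|_2^2,& y_2&=y_1+\|\sqrt\rho\,\dot u\|_2^2,\\
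y_3&=y_2+\|\nabla\dot u\|_2^2+\|\nabla u\|_4^4,\qquad& y_4&=y_3+\|\nabla\dot u\|_q^2,
\end{aligned}
$$

and $\alpha=1+\|\nabla u\|_p^2$. Since $Lw=\rho\dot u-\nu v$, elliptic regularity and (2.2) give

$$\|\nabla w\|_{H^1}^2+\|\nabla u\|_q^2\le Cy_2,\qquad\|\dot u\|_{D^1}^2+\|\nabla w\|_{W^{1,q}}^2\le Cy_3 .$$

We have $\|g^2\|_q\le C\|g^2\|_{H^1}\le C\|g\|_p\|g\|_{W^{1,q}}$. Applying this to $\nabla w$ and using (2.1), we find

$$\alpha\le Cy_1^{1-s}y_2^s,\qquad\|\nabla u\|_4^4\le C\alpha y_2,\qquad\|\nabla u\|_{2q}^4\le C\alpha y_3.\tag{5.3}$$

Suppose that $\rho\dot f=Lf+\operatorname{div}Q$. Test this equation with $f$ and with $\dot f$, and use $D\nabla f=\nabla\dot f-\nabla f\,\nabla u$. We obtain

$$\frac12\frac d{dt}\int\rho|f|^2+\mathcal B(f,f)=-\int Q:\nabla f,\tag{5.4}$$

$$
\begin{aligned}
&\frac d{dt}\Big(\tfrac12\mathcal B(f,f)+\int Q:\nabla f\Big)+\int\rho|\dot f|^2\\
&\qquad\le C\int\Big(|\dot Q|+|\nabla u|\big(|\nabla f|+|Q|\big)\Big)|\nabla f|.
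\end{aligned}\tag{5.5}
$$

Take $f=u$ and $Q=-\pi I$ in (5.5). Since $\dot\pi=-\gamma Z^\gamma\operatorname{div}u$, the right side is at most

$$Cy_1+C\|\nabla u\|_3^3\le C(\alpha y_1y_2)^{1/2}.$$

For a matrix field $\Sigma$, the operator $\partial_t+\operatorname{div}(u\,\cdot)$ maps $\operatorname{div}\Sigma$ to $\operatorname{div}(\dot\Sigma+\Sigma\operatorname{div}u-\Sigma\nabla u^{\mathsf T})$. Applying it to the momentum equation gives $\rho\ddot u=L\dot u+\operatorname{div}Q_1$, where

$$|Q_1|\le C\big(|\nabla u|+|\nabla u|^2\big),\qquad|\dot Q_1|\le C(1+|\nabla u|)R,\qquad R:=|\nabla\dot u|+|\nabla u|+|\nabla u|^2 .$$

By (5.3), $\|Q_1\|_2^2\le C\alpha y_2$. This controls the right side of (5.4) for $f=\dot u$.

The elliptic estimate

$$\|\nabla\dot u\|_q\le C\big(\|\rho\ddot u\|_2+\|\nabla\dot u\|_2+\|Q_1\|_{L^2\cap L^q}\big)$$

and (5.3) give $y_4+\|R\|_q^2\le C(\|\sqrt\rho\,\ddot u\|_2^2+\alpha y_3)$. Both $\frac d{dt}\|\nabla u\|_4^4$ and the right side of (5.5) for $f=\dot u$ are bounded by

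$$C\int(1+|\nabla u|)R^2\le Cy_3+C(\alpha y_3)^{1/2}\|R\|_q .$$

With $C_2$ sufficiently large, define

$$
\begin{gathered}
Y_1=C_2+\tfrac12\mathcal B(u,u)-\int\pi\operatorname{div}u,\qquad Y_2=Y_1+\|\sqrt\rho\,\dot u\|_2^2,\\
Y_3=\tfrac12\mathcal B(\dot u,\dot u)+\int Q_1:\nabla\dot u+C_2\big(Y_2+\|\nabla u\|_4^4\big).
\end{gathered}
$$

Then $Y_i$ is comparable to $y_i$, and Young's inequality gives

$$Y_i'+c\,y_{i+1}\le C\alpha Y_i\qquad(i=1,2,3).\tag{5.6}$$

**Step 2. The initial layer.** Fix $T$ in the interval under consideration. We have $\omega(T)\le C\varepsilon_1$, which we may assume is at most $1$. Put $\Gamma=\omega(T)T^{(s-1)/2}\ge1$.

Let $g$ be the sum of $u_0''$ and the projection of $u_0'$ onto the frequencies where $1-\Delta\le T^{-1}$. Then $\|u_0-g\|_2\le\omega(T)T^{s/2}$ and $\|g\|_{D^1}\le C\Gamma$. The function $f=u-g$ satisfies

$$\frac12\frac d{dt}\int\rho|f|^2+\mathcal B(u,u)=\mathcal B(u,g)+\int\pi\operatorname{div}f-\int\rho(u\cdot\nabla g)\cdot f .$$

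By (2.1), the last term is at most

$$C\|\nabla g\|_2\|u\|_q\|\rho^{1/p}f\|_p\le C\Gamma\|\sqrt\rho f\|_2^{1-s}(y_1+\Gamma^2)^{(1+s)/2}.$$

Hence

$$\frac d{dt}\|\sqrt\rho f\|_2^2+cy_1\le C\Gamma^2+C\Gamma^{2/(1-s)}\|\sqrt\rho f\|_2^2 .$$

Since $T\Gamma^{2/(1-s)}=\omega(T)^{2/(1-s)}\le1$, Gronwall's lemma gives

$$\int_0^Ty_1\le C\omega(T)^2T^s.\tag{5.7}$$

**Step 3. Smoothing and the density bound.** By (5.3) and (5.6),

$$Y_1'+cy_2\le CY_1^{1+1/(1-s)}.$$

By (5.7), $Y_1\le C\omega(T)^2T^{s-1}$ at some time in $(0,T/8)$. If $\varepsilon_1$ is small, $Y_1$ stays below twice this bound until time $T$. Thus

$$\sup_{[T/8,T]}y_1+\int_{T/8}^Ty_2\le C\omega(T)^2T^{s-1},\qquad\int_{T/8}^T\alpha\le C\omega(T)^2 .$$

Next apply (5.6) with $i=2$, starting at a time in $[T/8,T/4]$ where $y_2$ does not exceed its mean over that interval. Then do the same with $i=3$ on $[T/4,T/2]$. This gives

$$y_i(T)+\int_{T/2}^Ty_{i+1}\le C\omega(T)^2T^{s-i}\qquad(i=1,2,3).\tag{5.8}$$

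By (2.1), $\|g\|_\infty\le C\|g\|_q^{1-s}\|g\|_{W^{1,q}}^s$. Therefore $\|\nabla w\|_\infty^2\le Cy_2^{1-s}y_3^s$ and $\|\dot u\|_\infty^2\le Cy_3^{1-s}y_4^s$. With (5.8), we obtain

$$
\|\nabla w(t)\|_\infty+\|G(t)\|_\infty+\|\operatorname{div}u(t)\|_\infty\le\frac{C\omega(t)}t,\qquad
\int_{T/2}^Tt^{1/2}\|\dot u\|_\infty\,dt\le C\omega(T).\tag{5.9}
$$

For small $\varepsilon_1$, these estimates imply (1.6) and (5.2). In particular $Z\le\frac32M$, so the assumption $Z\le2M$ propagates.

**Step 4. The smooth solution reaches $T_0$.** Suppose that its maximal time satisfies $T_{\max}\le T_0$. On $[T_{\max}/2,T_{\max})$, the quantity $y_3$ is bounded, and $\rho,Z$ are bounded above and below.

Both components of $\zeta=(\log\rho,\log Z)$ have material derivative $-G-\pi/\nu$. For $n\in\{2,q\}$ this gives

$$\frac d{dt}\|\nabla\zeta\|_n\le C(1+\|\nabla u\|_\infty)(1+\|\nabla\zeta\|_n).$$

The logarithmic estimate for singular integrals [BKM], applied to $\nabla v$, gives $\|\nabla u\|_\infty\le C\log(e+\|\nabla\zeta\|_q)$. Hence $\nabla\zeta$ and $\nabla^2u$ remain bounded in $L^2\cap L^q\subset L^3\cap L^6$, and $u$ remains bounded in $W^{1,\infty}$.

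Differentiate the equation for $\zeta$ up to three times. Differentiate $\partial_tu=\rho^{-1}(Lu-\nabla\pi)-u\cdot\nabla u$ up to twice, and test with the corresponding derivative of $-Lu$. The mixed commutator terms satisfy

$$\|\nabla^2u\,\nabla^2\zeta\|_2+\|\nabla^3u\,\nabla\zeta\|_2\le C\|\nabla^2\zeta\|_6+C\|\nabla^3u\|_3\le\epsilon\|\nabla u\|_{H^3}+C_\epsilon\|(\nabla\zeta,\nabla u)\|_{H^2}.$$

The other terms are controlled by the Moser product and composition estimates, and the fourth derivatives of $u$ are absorbed by the viscosity. We obtain a linear Gronwall inequality for $\|(\nabla\zeta,\nabla u)\|_{H^2}^2$. The $H^3$ norm thus stays bounded, a contradiction.

**Step 5. Rough data.** Approximate $u_0'$ and $u_0''$ by test functions in their respective spaces, using $H^1$ for $u_0''$ when $Z_\infty>0$. Approximate $\theta_0$ almost everywhere by smooth functions with the same bounds, constant near infinity. Replace $Z_0$ by $e^{\Delta/j}Z_0$. If $Z_\infty=0$, add to this a positive constant that tends to zero sufficiently fast. The energies and the integrals $\int_0^{T_0}\omega\,dt/t$ then converge. So the smooth solutions $(\rho^j,Z^j,u^j)$ exist on $[0,T_0]$ for large $j$, with uniform bounds.

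We have

$$\dot G=\operatorname{div}\dot u-\operatorname{tr}\big((\nabla u)^2\big)+\gamma\nu^{-1}Z^\gamma\operatorname{div}u.$$

Thus (5.8) bounds $u^j$ and $G^j$ in $H^1_{\rm loc}((0,T_0]\times\Omega)$. With (5.7), a subsequence of each converges strongly in $L^2(0,T_0;L^2_{\rm loc})$. Let $\rho,Z$ be weak-* limits of $\rho^j,Z^j$. They solve the continuity equations and are bounded, so they satisfy (1.3) by [DL].

Strong convergence of $Z^j$ follows from Lions' argument [Li]. Denote weak limits by $\langle\cdot\rangle$, and put $\mathfrak d=\langle Z\log Z\rangle-Z\log Z\ge0$. Strong convergence of $G^j$ and monotonicity of the pressure give

$$\partial_t\mathfrak d+\operatorname{div}(\mathfrak du)=-\nu^{-1}\big(\langle Z^{\gamma+1}\rangle-Z\langle Z^\gamma\rangle\big)\le0,\qquad\mathfrak d(0)=0 .$$

By (5.8), $u\in L^1L^\infty$. Testing with $e^{-\sqrt{1+|x|^2}}$, or with $1$ on the torus, gives $\mathfrak d=0$. Hence a subsequence of $Z^j$ converges almost everywhere, and the limit solves (1.1). The bounds (1.4), (1.6) and (5.2) follow by lower semicontinuity. ∎

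### Proof of Theorem 1

Let $T^*$ be the supremum of the times $T$ for which a regular solution exists on $[0,T]$. Proposition 5.1 gives $T^*>0$. By Theorem 3, these solutions agree with one another and with every weak solution. This proves **(a)**.

We next explain how to restart a regular solution. Testing $\rho\dot u=Lu-\nabla\pi$ with $u$ and using (1.3) gives the energy equality between positive times. So, for almost every $t_1\in(0,T^*)$, the solution after time $t_1$ is a weak solution with data $(\rho,Z,u)(t_1)$. Apply Proposition 5.1 at $t_1$, with $u_0'=0$ and $u_0''=u(t_1)$. By Theorem 3, the new solution agrees with the old one on their overlap. Together they form a regular solution, and hence $t_1+T_0\le T^*$.

**(b)** Suppose that $T^*<\infty$ and that $\rho$ is bounded. The restart argument and (5.1) give

$$1+\|u(t)\|_{D^1}\ge c(T^*-t)^{-(1-s)/2}.\tag{5.10}$$

For $d=3$, this and (2.2) prove the claim.

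Let $d=2$. Inequality (5.5) with $f=u$ remains valid for regular solutions at positive times. Indeed, $\nabla u$ solves $D\nabla u=\nabla\dot u-(\nabla u)^2$ and is locally bounded in time with values in $L^n$ for all $2\le n<\infty$. The commutator lemma of [DL] therefore justifies the chain rule. In two dimensions,

$$\|\nabla u\|_3^3\le C+C\|\nabla w\|_2^2\|\nabla w\|_{H^1}\le Cy_1y_2^{1/2}.$$

It follows that $Y_1'\le Cy_1Y_1$. Since $y_1$ is integrable by (1.4), it stays bounded as $t\to T^*$. This contradicts (5.10).

**(c)** Apply Proposition 5.1 with $5M$ in place of $M$. By (5.1), there is a time $T_0=T_0(M)$ that works for all sufficiently small $\varepsilon$ and all data with

$$Z_0\le4M,\qquad\|u_0''\|_{D^1}\le M,\qquad E_0+\|u_0'\|_{B^s_{2,1}}\le\varepsilon.\tag{5.11}$$

On $[0,T_0]$ we have $Z\le6M$. It suffices to show that (5.11) holds again, with $u_0'=0$, on a set of times of positive measure in $[T_0/2,T_0]$. We can then restart indefinitely.

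The energy inequality gives $\int_0^{T_0}\big(\|u\|_{D^1}^2+\|G\|_2^2\big)\le C\varepsilon$. So, for small $\varepsilon$, we have $\|u(t_1)\|_{D^1}\le M$ on such a set of times $t_1$.

For $0<t_*<T_0$, use the first bound of (5.2) on $(0,t_*)$. On $(t_*,T_0)$, interpolate $L^\infty$ between $L^2$ and $W^{1,q}$. For some $\vartheta>0$ this gives

$$\int_0^{T_0}\|G\|_\infty\le C\big(\varepsilon+t_*^{(1-s)/2}\big)+C(t_*)\varepsilon^\vartheta .$$

Choose first $t_*$ and then $\varepsilon$ so that

$$\int_0^{T_0}\|G\|_\infty<\frac{T_0}{2\nu}\big((2M)^\gamma-M^\gamma\big).\tag{5.12}$$

By (3.7), along almost every particle path,

$$(\log z)'=-G-\nu^{-1}(z^\gamma-Z_\infty^\gamma),$$

and $Z_\infty\le M$. Suppose that $z(t_1)>4M$. The last bound of (5.2) then gives $z>2M$ on all of $[0,t_1]$. Since $t_1\ge T_0/2$, (5.12) forces $z(t_1)<z(0)\le4M$, a contradiction. Hence $Z(t_1)\le4M$, and (5.11) holds at time $t_1$. ∎
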